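\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\backslash}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[The converse of Sunada's theorem]{Strongly isospectral manifolds and the converse of Sunada's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J53 (primary); 58J50, 53C20, 22E40 (secondary).}
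\keywords{strongly isospectral, natural operators, representation equivalence, lowest eigenvalue}

\begin{document}

\begin{abstract}
We prove the converse of the generalized Sunada theorem for arbitrary smooth metrics: two compact Riemannian manifolds are strongly isospectral if and only if they are quotients $\Gamma\ba X$, $\Gamma'\ba X$ of one simply connected manifold $X$ by representation equivalent subgroups of $\Iso(X)$. This was known in constant curvature. It is enough to compare the lowest eigenvalue, with its multiplicity, of each operator in an explicit family of natural operators of Laplace type. Without the multiplicities, these lowest eigenvalues determine exactly $X$ and the set of irreducible constituents of $L^2(\Gamma\ba\Iso(X))$. In particular, they are a complete set of isometry invariants for compact simply connected manifolds.
\end{abstract}

\maketitle

\section*{Introduction}

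If $M$ is a compact Riemannian manifold, the metric defines many differential operators on the tensor bundles of $M$, for instance the Hodge, Bochner and Lichnerowicz Laplacians. Such operators are called \emph{natural}. Two manifolds are \emph{strongly isospectral} if every natural self-adjoint elliptic operator has the same spectrum on both, counting multiplicities.

Strongly isospectral manifolds can have quite different topology. Lauret, Miatello and Rossetti \cite{LMR} found flat examples whose cohomology rings are not isomorphic, including pairs in which only one manifold is K\"ahler. Among hyperbolic $3$-manifolds, the cohomology rings \cite{Te} and the torsion in homology \cite{BP} can also differ. All these examples come from Sunada's theorem \cite{Su}. In the general form due to DeTurck and Gordon \cite{DG} and B\'erard \cite{Be}, it says that $\Gamma\ba X$ and $\Gamma'\ba X$ are strongly isospectral if $\Gamma$ and $\Gamma'$ are \emph{representation equivalent} in $G=\Iso(X)$, that is, if $L^2(\Gamma\ba G)\cong L^2(\Gamma'\ba G)$ as unitary representations of $G$.

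In order to decide what strongly isospectral manifolds must share, one needs to know whether there is any other way to produce them. Pesce \cite{Pe1} proved the converse of Sunada's theorem for $X=S^n$ and $X=H^n$, and Lauret \cite{La} proved it for $X=\R^n$. The question is raised in \cite[\S1]{La} for homogeneous $X$; see also \cite[\S2]{BPR}. There are related converses for generic metrics on a given covering \cite{Pe2}, for quotients of compact symmetric spaces of rank one \cite{LM}, for twisted Laplacians on covers of a common orbifold \cite{CP}, and for congruence hyperbolic surfaces \cite{KM}. In all these results a common Riemannian cover is either assumed or supplied by constant curvature. For the Laplacian on functions there need not be a common cover, since Schueth \cite{Sch} has constructed isospectral deformations of simply connected manifolds.

Our purpose is to prove the converse with no hypothesis on the metrics. We show in Theorem~\ref{thm:main} that \emph{strongly isospectral manifolds have isometric universal covers $X$, and their fundamental groups are representation equivalent in $\Iso(X)$}. Thus a simply connected manifold is strongly isospectral to no other manifold. Also, negatively curved manifolds that are not locally symmetric are strongly isospectral only if they come from almost conjugate subgroups of a finite group (Corollary~\ref{coro:finite}).

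The proof uses only the lowest eigenvalues, with their multiplicities, of the operators
\[
D=\nabla^*\nabla+|R|^2-i\sum_{j=1}^n a(e_j)\nabla_{e_j}+a(R)+b ,
\]
where $R$ is the curvature tensor and $a,b$ are constant $\mathrm O(n)$-invariant coefficients (Definition~\ref{def:D}). In Theorem~\ref{thm:sets} we find what these lowest eigenvalues determine when the multiplicities are ignored: the universal cover $X$ and the set of irreducible representations that occur in $L^2(\Gamma\ba\Iso(X))$. Consequently they determine every eigenvalue of every natural self-adjoint elliptic operator, and they distinguish any two non-isometric simply connected manifolds.

The first step is to turn inequalities between lowest eigenvalues into an operator between the $L^2$-spaces of the two frame bundles that commutes with parallel transport and with the curvature (Theorem~\ref{thm:convex}). We do this by a convexity argument. It adapts, to unbounded operators and in the presence of a group action, two ideas from operator theory. The first is that linear matrix inequalities determine an irreducible tuple of matrices up to unitary equivalence \cite{Ar1}, \cite{HKM}. The second is that control of a sum of squares forces a compression to be multiplicative \cite{Ar2}.

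In Section~\ref{sec:main} we obtain the common cover from such an operator by means of Ambrose's theorem. We then show that the operator is a transplantation in the sense of B\'erard, and this gives the main results. Some open questions are listed in Remark~\ref{rem:open}.

In Section~\ref{sec:applications} we return to the setting of \cite{LMR}. Although the K\"ahler property and the cohomology ring are not preserved by strong isospectrality, we show that the restricted holonomy group, the ring of real Pontryagin classes and the signature (up to orientation) are. We also give the converse of Sunada's theorem for homogeneous vector bundles.

\section{Preliminaries}

Riemannian manifolds will be connected and without boundary, of a fixed dimension $n$, with $C^\infty$ metrics. Objects attached to a second manifold $M'$ carry a prime when this is needed.

\subsection*{Frame bundles}

We refer to \cite{KN} for the standard facts used here. Let $M$ be a complete Riemannian manifold and let $K=\mathrm O(n)$. The frame bundle $P$ of $M$ consists of the linear isometries $u:\R^n\to T_pM$, $p\in M$, and $K$ acts on it on the right by composition. For $x\in\R^n$, let $Z_x$ be the vector field on $P$ whose value at $u$ is the horizontal lift of $ux$. Its flow transports $u$ in parallel along the geodesic with initial velocity $ux$. We denote the time one map by $u\mapsto u\cdot x$. We regard the curvature tensor as the function
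\[
R:P\to(\R^n)^{\otimes4},\qquad R(u)_{ijkl}=\langle R(ue_i,ue_j)ue_k,ue_l\rangle .
\]
For $k\in K$ one has
\begin{equation}\label{eq:cov}
(uk)\cdot x=(u\cdot kx)k,\qquad R(uk)=k^{-1}R(u).
\end{equation}

We give $P$ the measure that is locally the product of the Riemannian measure and the Haar probability measure of $K$. It is invariant under $K$. It is also invariant under the flow of $Z_x$, because $[Z_x,Z_y]$ is vertical and the bracket of $Z_x$ with a fundamental vertical field is horizontal.

A \emph{move} is a finite sequence $\omega$ of elements of the disjoint union $K\sqcup\R^n$. Applying its terms to $u$ in order gives a frame $u\cdot\omega$. The same move acts on the frame bundle of every complete $n$-manifold, and moves commute with local isometries. Any two frames of $M$ differ by a move, since any two points are joined by a geodesic. We shall use Ambrose's theorem in the following form.

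\begin{theorem}[\cite{Am}, see also {\cite[Ch.~1]{CE}}]\label{thm:ambrose}
Let $u$ and $u'$ be frames of complete simply connected Riemannian manifolds $X$ and $X'$. If $R(u\cdot\omega)=R'(u'\cdot\omega)$ for every move $\omega$, then there is an isometry $X\to X'$ whose differential takes $u$ to $u'$.
\end{theorem}

\subsection*{Natural operators}

Let $K$ act on functions on $P$ by $(kf)(u)=f(uk)$. For a finite dimensional unitary representation $V$ of $K$ we set $E_V=P\times_KV^*$. These bundles are the direct sums of the $\mathrm O(n)$-invariant subbundles of the complexified tensor bundles. The smooth sections of $E_V$ are the $K$-equivariant linear maps
\[
S:V\to C^\infty(P).
\]
If $M$ is compact, the $L^2$-norm of the section is the Hilbert--Schmidt norm $\|S\|=(\tr S^*S)^{1/2}$.

A \emph{natural operator} $D$ on $E_V$ assigns to each Riemannian $n$-manifold $M$ a differential operator $D_M$ on the sections of $E_V$, in a way compatible with local isometries. Elliptic operators are understood to have positive order. The compact manifolds $M$ and $M'$ are \emph{strongly isospectral} if $D_M$ and $D_{M'}$ have the same eigenvalues, with the same multiplicities, for every natural self-adjoint elliptic operator $D$.

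Some authors also require $D$ to be strongly elliptic, to have coefficients that are polynomials in the curvature and its derivatives, or to act on a real bundle. This will make no difference. The operators in Definition~\ref{def:D} satisfy the first two requirements, and passing to the underlying real bundle only doubles all multiplicities.

\subsection*{Representation equivalence}

Let $M=\Gamma\ba X$ be compact, where $X$ is the universal cover and $\Gamma$ is the group of deck transformations. The Lie group $G=\Iso(X)$ acts freely and properly on the frame bundle $\cF$ of $X$. Thus $\cF\to Y:=G\ba\cF$ is a principal $G$-bundle, and $P=\Gamma\ba\cF$ is a fibre bundle over $Y$ with fibre $\Gamma\ba G$. In particular $Y$ and $\Gamma\ba G$ are compact. It follows that $G$ is unimodular and that the right regular representation $\rho$ decomposes as a Hilbert sum
\[
L^2(\Gamma\ba G)=\bigoplus_{\pi\in\widehat G}n_\Gamma(\pi)\,\pi,\qquad n_\Gamma(\pi)<\infty
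\]
(see \cite[Ch.~9]{DE}). Two such groups $\Gamma,\Gamma'\subset G$ are \emph{representation equivalent} if $n_\Gamma(\pi)=n_{\Gamma'}(\pi)$ for all $\pi$.

We regard a function $f$ on $P$ as a $\Gamma$-invariant function on $\cF$. For $u\in\cF$ we define a function $f_u$ on $\Gamma\ba G$ by
\begin{equation}\label{eq:fu}
f_u(g)=f(gu),\qquad\text{so that}\quad f_{hu}=\rho(h)f_u\quad(h\in G).
\end{equation}
This is the restriction of $f$ to a fibre of $P\to Y$. Hence, for fixed $u$, the map $f\mapsto f_u$ takes $C^\infty(P)$ onto $C^\infty(\Gamma\ba G)$.

Fix a Haar measure on $G$. In a local trivialization of $\cF\to Y$, the $G$-invariant measure of $\cF$ is the product of the Haar measure and a smooth positive measure $dy$ on the base. Since $G$ is unimodular, $dy$ does not depend on the trivialization. Therefore
\begin{equation}\label{eq:fubini}
\int_Pf=\int_Y\Big(\int_{\Gamma\ba G}f_u\Big)\,dy\qquad(y=Gu)
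\end{equation}
for continuous $f$, and $dy$ is independent of $\Gamma$.

\section{Construction of intertwining operators}\label{sec:construction}

In this section we obtain operators between the $L^2$-spaces of two frame bundles from information on lowest eigenvalues. Only a few properties of frame bundles are needed. We list them, so that the results also apply to quotients of Lie groups.

Let $K$ be a compact Lie group and let $W=W_1\oplus W_0$ be an orthogonal sum of finite dimensional real orthogonal representations of $K$. Fix an orthonormal basis $w_1,\dots,w_d$ of $W$ contained in $W_1\cup W_0$.

\begin{defi}\label{def:space}
A \emph{$(K,W)$-space} is a closed manifold $P$, possibly disconnected, with a smooth positive measure, a smooth right action of $K$ preserving the measure, and operators $T_w$ on $C^\infty(P)$, depending linearly on $w\in W$, with the following properties.
\begin{enumerate}
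\item[(a)] For $w\in W_1$, $T_w=-iZ_w$, where $Z_w$ is a real vector field whose flow preserves the measure. For $w\in W_0$, $T_w$ is multiplication by a smooth real function.
\item[(b)] $kT_wk^{-1}=T_{kw}$ for all $k\in K$ and $w\in W$.
\item[(c)] At each point, the $Z_w$ and the tangent space of the $K$-orbit span the tangent space of $P$.
\end{enumerate}
\end{defi}

By \eqref{eq:cov}, the frame bundle of a compact Riemannian manifold is a $(K,W)$-space, with
\begin{equation}\label{eq:riem}
K=\mathrm O(n),\qquad W_1=\R^n,\qquad W_0=(\R^n)^{\otimes4},
\end{equation}
where $T_w$ is multiplication by $\langle R,w\rangle$ for $w\in W_0$.

We write $T_j=T_{w_j}$. Fix an orthonormal basis of the Lie algebra of $K$ for an $\mathrm{Ad}(K)$-invariant inner product, and let $\xi_1,\dots,\xi_s$ be the corresponding vector fields on $P$. The operator
\begin{equation}\label{eq:L}
L=1+\sum_jT_j^2-\sum_l\xi_l^2
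\end{equation}
is positive, self-adjoint and elliptic, and it commutes with $K$. Its quadratic form $\|f\|^2+\sum\|T_jf\|^2+\sum\|\xi_lf\|^2$ defines the topology of the first Sobolev space $L^2_1(P)$.

For $w\in W_1\cup W_0$, the unitary group $e^{itT_w}$ is either composition with a flow or multiplication by a function, so it preserves $C^\infty(P)$. Let $\mathbb F$ be the free group on the set $K\sqcup W_1\sqcup W_0$. It acts unitarily on $L^2(P)$, with $w$ acting as $e^{iT_w}$. The terms \emph{invariant subspace} (always closed), \emph{irreducible} and \emph{intertwining operator} (always bounded) will refer to this representation. Adjoints of intertwining operators, and orthogonal projections onto invariant subspaces, are intertwining operators. An intertwining operator defined on an invariant subspace will be extended by zero on the orthogonal complement.

\begin{lemma}\label{lem:basic}
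Let $P$ and $P'$ be $(K,W)$-spaces.

\textup{(i)} An intertwining operator $U:L^2(P)\to L^2(P')$ maps $C^\infty(P)$ into $C^\infty(P')$, and on smooth functions it commutes with the $T_w$ and with $L$.

\textup{(ii)} $L^2(P)$ is a Hilbert sum of irreducible subspaces, and each equivalence class $\sigma$ occurs with a finite multiplicity $n_P(\sigma)$.
\end{lemma}

\begin{proof}
By (c), $L^2_1$ is the intersection of the domains of the generators $T_j$ and $\xi_l$. Since $U$ and $U^*$ commute with the corresponding unitary groups, they preserve $L_1^2$ and commute there with $T_j$ and $\xi_l$. Hence, if $f$ is in the domain of $L$ and $f'\in L^2_1(P')$, the sesquilinear form of $L$ takes the value $\langle Lf,U^*f'\rangle$ at $(Uf,f')$. This says that $Uf$ is in the domain of $L$ and $LUf=ULf$. Since $C^\infty$ is the intersection of the domains of the powers of $L$, (i) follows.

For (ii) we use the usual argument for compact quotients. If $\cH$ is invariant, (i) shows that it is the Hilbert sum of the finite dimensional spaces $\cH(\mu)=\cH\cap\ker(L-\mu)$. Suppose $\cH(\mu)\neq0$. Choose an invariant $\cH_1\subset\cH$ for which $\dim\cH_1(\mu)$ is positive and as small as possible, and replace $\cH_1$ by the invariant subspace generated by $\cH_1(\mu)$. In any invariant orthogonal splitting of $\cH_1$, one summand contains $\cH_1(\mu)$, by minimality. So $\cH_1$ is irreducible, and Zorn's lemma gives the decomposition. Equivalent summands contribute the same eigenvalues of $L$, so the multiplicities are finite.
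\end{proof}

We now define the operators whose lowest eigenvalues will be compared. We denote by $\Herm(V)$ the real vector space of self-adjoint endomorphisms of $V$, on which $K$ acts by conjugation.

\begin{defi}\label{def:D}
Let $V$ be a finite dimensional unitary representation of $K$, let $A\in\Hom_K(W,\Herm(V))$ and let $B\in\Herm(V)^K$. Set $A_j=A(w_j)$. On each $(K,W)$-space $P$, these data define an operator on equivariant maps $S:V\to C^\infty(P)$ by
\begin{equation}\label{eq:D}
DS=\sum_jT_j^2S+\sum_jT_jSA_j+SB .
\end{equation}
We denote by $\cD$ the family of these operators, indexed by all triples $(V,A,B)$.
\end{defi}

The sums in \eqref{eq:D} do not depend on the orthonormal basis of $W$, so $DS$ is equivariant by (b). In the Riemannian case \eqref{eq:riem}, $D$ is the natural operator of Laplace type on $E_V$ given in an orthonormal frame by
\[
D=\nabla^*\nabla+|R|^2-i\sum_{j=1}^n a(e_j)\nabla_{e_j}+a(R)+b,
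\]
where $a(w)$ and $b$ are the transposes of $A(w)$ and $B$.

In general, $D$ is symmetric and its quadratic form is
\begin{equation}\label{eq:form}
\langle DS,S\rangle=e(S)+\sum_j\tr(S^*T_jS\,A_j)+\tr(S^*S\,B),
\end{equation}
where $e(S)=\sum_j\|T_jS\|^2$. For equivariant $S$ one has $-\sum\xi_l^2S=SC$, with $C$ the Casimir endomorphism of $V$. Thus $D$ is the restriction to equivariant maps of a $K$-invariant self-adjoint elliptic system on $P$ with principal part $L$. So its spectrum is discrete and bounded below, and its eigenvectors are smooth.

By Lemma~\ref{lem:basic}, $D$ commutes with $S\mapsto US$ for every intertwining operator $U$. For an invariant subspace $\cH\subset L^2(P)$, we let $\lambda(D,\cH)$ be the lowest eigenvalue of $D$ on $\Hom_K(V,\cH)$, or $+\infty$ if this space is zero. It is the infimum of \eqref{eq:form} over the smooth $S\in\Hom_K(V,\cH)$ of norm one, and it depends only on the equivalence class of $\cH$. We abbreviate $\lambda(D,P)=\lambda(D,L^2(P))$.

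\begin{theorem}\label{thm:convex}
Let $P$ and $P'$ be $(K,W)$-spaces, and let $\cH\subset L^2(P)$ and $\cH'\subset L^2(P')$ be invariant subspaces, with $\cH\neq0$. If
\begin{equation}\label{eq:hyp}
\lambda(D,\cH')\le\lambda(D,\cH)\qquad\text{for every }D\in\cD,
\end{equation}
then there is a nonzero intertwining operator $\cH\to\cH'$.
\end{theorem}

\begin{proof}
We shall construct an isometry $J:\cH\to\cH'\otimes\ell^2$ whose components are intertwining operators. Here $K$ and the $T_w$ act on the first factor.

\smallskip
\emph{Step 1.} Let $S:V\to\cH$ be smooth and equivariant and let $\varepsilon>0$. We claim that there are an integer $m$ and a smooth equivariant map $S':V\to\cH'\otimes\C^m$ such that, for all $j$,
\begin{equation}\label{eq:step1}
\begin{gathered}
\|S'^*S'-S^*S\|<\varepsilon,\qquad \|S'^*T_jS'-S^*T_jS\|<\varepsilon,\\
e(S')<e(S)+\varepsilon.
\end{gathered}
\end{equation}
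Consider the finite dimensional real vector space
\[
\mathcal Z=\R\oplus\Hom_K(W,\Herm(V))\oplus\Herm(V)^K,
\]
with the inner product $cc'+\sum_j\tr(A_jA_j')+\tr(BB')$. By (b),
\[
z(S)=\big(e(S),\ w\mapsto S^*T_wS,\ S^*S\big)
\]
is a point of $\mathcal Z$. Let $\mathcal C$ be the set of all points $z(S')+(t,0,0)$, where $t\ge0$ and $S':V\to\cH'\otimes\C^m$ is smooth and equivariant, with $m$ arbitrary. Since $z(S_1'\oplus S_2')=z(S_1')+z(S_2')$ and $z(rS')=r^2z(S')$ for real $r$, this is a convex cone. It suffices to show that $z(S)$ lies in its closure.

If not, there is $(c,A,B)\in\mathcal Z$ whose inner product is nonnegative with every point of $\mathcal C$ and negative with $z(S)$. We have $c\ge0$ because $(1,0,0)\in\mathcal C$. The first coordinate is nonnegative on $\mathcal C$, so both properties persist if $c$ is increased slightly. After rescaling we may therefore assume that $c=1$. Let $D$ be the operator defined by $(V,A,B)$. By \eqref{eq:form}, $\lambda(D,\cH)<0\le\lambda(D,\cH')$, which contradicts \eqref{eq:hyp}. This proves the claim.

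\smallskip
\emph{Step 2.} Choose orthonormal bases $(\varphi_\alpha)$ of $\cH$ and $(\psi_\beta)$ of $\cH'$ consisting of eigenfunctions of $L$, with eigenvalues $\mu_\alpha$ and $\nu_\beta$. By Weyl's law,
\[
E:=\sum_\alpha e^{-\mu_\alpha}\sum_j\|T_j\varphi_\alpha\|^2\le\sum_\alpha\mu_\alpha e^{-\mu_\alpha}<\infty .
\]
For a positive integer $N$, the span $V_N$ of the $\varphi_\alpha$ with $\mu_\alpha\le N$ is a finite dimensional representation of $K$. We apply Step 1 with $V=V_N$, $S=e^{-L/2}|_{V_N}$ and $\varepsilon=e^{-N}/N$, and we set $J_N=S'e^{L/2}|_{V_N}$. This map is equivariant and, by \eqref{eq:step1}, for $\varphi_\alpha,\varphi_\gamma\in V_N$ it satisfies
\begin{align}
|\langle J_N\varphi_\alpha,J_N\varphi_\gamma\rangle-\langle\varphi_\alpha,\varphi_\gamma\rangle|&\le 1/N,\label{eq:J1}\\
|\langle T_jJ_N\varphi_\alpha,J_N\varphi_\gamma\rangle-\langle T_j\varphi_\alpha,\varphi_\gamma\rangle|&\le 1/N,\label{eq:J2}\\
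\sum_{\mu_\alpha\le N}e^{-\mu_\alpha}\sum_j\|T_jJ_N\varphi_\alpha\|^2&\le E+1/N.\label{eq:J3}
\end{align}

Fix $\alpha$. The norms of $J_N\varphi_\alpha$ and $T_jJ_N\varphi_\alpha$ are bounded independently of $N$, by \eqref{eq:J1} and \eqref{eq:J3}. So are those of $\xi_lJ_N\varphi_\alpha=J_N\xi_l\varphi_\alpha$, because $\xi_l\varphi_\alpha$ is a fixed linear combination of the $\varphi_\gamma$ with $\mu_\gamma=\mu_\alpha$. Hence, writing $J_N\varphi_\alpha=\sum_\beta\psi_\beta\otimes v^N_{\alpha\beta}$, we have
\begin{equation}\label{eq:tight}
\sum_\beta\nu_\beta\,\|v^N_{\alpha\beta}\|^2\le C_\alpha,
\end{equation}
with $C_\alpha$ independent of $N$. We put $v^N_{\alpha\beta}=0$ if $\mu_\alpha>N$.

Enumerate the pairs $(\alpha,\beta)$ once and for all. For each $N$, the Gram--Schmidt process gives a linear isometry $\C^m\to\ell^2$ that sends, for every $r$, the $r$-th vector $v^N_{\alpha\beta}$ into the span of the first $r$ basis vectors of $\ell^2$. We compose $J_N$ with this isometry in the second factor. This affects neither equivariance nor \eqref{eq:J1}--\eqref{eq:tight}. Now, for each $(\alpha,\beta)$, the $v^N_{\alpha\beta}$ form a bounded sequence in a fixed finite dimensional space. Passing to a diagonal subsequence, we may assume that all these sequences converge.

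By \eqref{eq:tight}, $\sum_{\nu_\beta>t}\|v^N_{\alpha\beta}\|^2\le C_\alpha/t$, and only finitely many $\beta$ have $\nu_\beta\le t$. Therefore $J_N\varphi_\alpha$ converges in norm to a vector $J\varphi_\alpha\in\cH'\otimes\ell^2$. The sequence is bounded in $L^2_1(P')\otimes\ell^2$, so the limit lies in this space and $T_jJ_N\varphi_\alpha$ converges weakly to $T_jJ\varphi_\alpha$.

By \eqref{eq:J1}, $J$ extends to an isometry $\cH\to\cH'\otimes\ell^2$, and it is equivariant because the $J_N$ are. From \eqref{eq:J2} we get
\begin{equation}\label{eq:compress}
\langle T_jJ\varphi_\alpha,J\varphi_\gamma\rangle=\langle T_j\varphi_\alpha,\varphi_\gamma\rangle .
\end{equation}
From \eqref{eq:J3}, weak lower semicontinuity of the norm and Fatou's lemma we get
\begin{equation}\label{eq:energy}
\sum_\alpha e^{-\mu_\alpha}\sum_j\|T_jJ\varphi_\alpha\|^2\le E .
\end{equation}

\smallskip
\emph{Step 3.} By Lemma~\ref{lem:basic}, $T_j\varphi_\alpha\in\cH$. So \eqref{eq:compress} says that $JT_j\varphi_\alpha$ is the orthogonal projection of $T_jJ\varphi_\alpha$ onto $J\cH$, and thus
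\[
\|T_jJ\varphi_\alpha-JT_j\varphi_\alpha\|^2=\|T_jJ\varphi_\alpha\|^2-\|T_j\varphi_\alpha\|^2 .
\]
We multiply by $e^{-\mu_\alpha}$ and add over $\alpha$ and $j$. By \eqref{eq:energy}, the result is at most $E-E=0$. Hence $T_jJ\varphi_\alpha=JT_j\varphi_\alpha$ for all $\alpha$ and $j$.

Let $U:\cH\to\cH'$ be a nonzero component of $J$, extended by zero, and let $w\in W_1\cup W_0$. By linearity, $T_wU\varphi_\alpha=UT_w\varphi_\alpha$. If $f\in C^\infty(P)$, its projection to $\cH$ is smooth, and the expansion of this projection in the $\varphi_\alpha$ converges in $L^2_1$. Since the generator $T_w$ is closed, $Uf$ lies in its domain and $T_wUf=UT_wf$. As $e^{itT_w}f$ is smooth for every $t$, the curve $e^{-itT_w}Ue^{itT_w}f$ has zero derivative. Thus $U$ commutes with $e^{iT_w}$ as well as with $K$, and it is an intertwining operator.
\end{proof}

\begin{coro}\label{coro:equiv}
Let $P$ and $P'$ be $(K,W)$-spaces. Suppose that every $D\in\cD$ has the same lowest eigenvalue, with the same multiplicity, on $P$ and on $P'$. Then there is a unitary intertwining operator $L^2(P)\to L^2(P')$.
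\end{coro}

\begin{proof}
If $\cH\subset L^2(P)$ is irreducible, then $\lambda(D,P')=\lambda(D,P)\le\lambda(D,\cH)$ for all $D$. By Theorem~\ref{thm:convex} and Schur's lemma, the class of $\cH$ occurs in $L^2(P')$. By symmetry, the same classes occur in $L^2(P)$ and in $L^2(P')$.

Let $\cH\subset L^2(P)$ be irreducible of class $\sigma$, and let $\cH'$ be the sum of the irreducible summands of $L^2(P)$ of all other classes. There is no nonzero intertwining operator $\cH\to\cH'$. By Theorem~\ref{thm:convex}, some $D\in\cD$ satisfies $\lambda(D,\cH)<\lambda(D,\cH')$. Then, both on $P$ and on $P'$, the lowest eigenvalue of $D$ is $\lambda(D,\cH)$ and only summands of class $\sigma$ contribute to it. If $r\ge1$ is its multiplicity on $\Hom_K(V,\cH)$, its multiplicities on $P$ and $P'$ are $r\,n_P(\sigma)$ and $r\,n_{P'}(\sigma)$. Hence $n_P(\sigma)=n_{P'}(\sigma)$ for every $\sigma$.
\end{proof}

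\begin{rem}\label{rem:countable}
For fixed $V$ and $\cH$, the function $(A,B)\mapsto\lambda(D,\cH)$ is either identically $+\infty$, or finite and concave, hence continuous. So in all our results $\cD$ may be replaced by a countable subfamily, obtained by choosing a countable dense set of pairs $(A,B)$ for one $V$ in each equivalence class.
\end{rem}

\section{Main results}\label{sec:main}

From now on $P$ and $P'$ are the frame bundles of compact Riemannian manifolds $M$ and $M'$, with the structure \eqref{eq:riem}, and we write $\lambda(D,M)=\lambda(D,P)$. We first determine all intertwining operators between $L^2(P)$ and $L^2(P')$.

For a move $\omega$ and $w\in W_0$, set
\[
(\tau_\omega f)(u)=f(u\cdot\omega),\qquad r_{\omega,w}(u)=\langle R(u\cdot\omega),w\rangle .
\]
Each $\tau_\omega$ is a product of operators $k\in K$ and $e^{iT_x}$, $x\in\R^n$, and $\tau_\omega T_w\tau_\omega^{-1}$ is multiplication by $r_{\omega,w}$. Thus every intertwining operator $U$ satisfies
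\begin{equation}\label{eq:commute}
U\tau_\omega=\tau_\omega U,\qquad U(r_{\omega,w}f)=r'_{\omega,w}\,Uf .
\end{equation}

\begin{lemma}\label{lem:cover}
If there is a nonzero intertwining operator $U:L^2(P)\to L^2(P')$, then the universal covers of $M$ and $M'$ are isometric.
\end{lemma}

\begin{proof}
It suffices to find $(u,u')\in P\times P'$ with $r_{\omega,w}(u)=r'_{\omega,w}(u')$ for all $\omega$ and $w$, because Theorem~\ref{thm:ambrose} then applies to lifts of $u$ and $u'$. Suppose there is no such pair. Since $P\times P'$ is compact, finitely many of these equations already have no common solution. The functions occurring in them form maps $\mathbf r:P\to\R^m$ and $\mathbf r':P'\to\R^m$ with disjoint compact images. By \eqref{eq:commute},
\[
U\big((\chi\circ\mathbf r)f\big)=(\chi\circ\mathbf r')\,Uf
\]
for every polynomial $\chi$ on $\R^m$, and hence, by uniform approximation, for every continuous $\chi$. Taking $\chi$ equal to $1$ on $\mathbf r(P)$ and to $0$ on $\mathbf r'(P')$, we obtain $U=0$, a contradiction.
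\end{proof}

In the next proposition, the passage from $U_0$ to $U$ is B\'erard's transplantation \cite{Be}, written on the frame bundle. What we need is that every intertwining operator arises in this way.

\begin{prop}\label{prop:transplant}
Let $M=\Gamma\ba X$ and $M'=\Gamma'\ba X$, with $X$ simply connected, and let $G=\Iso(X)$.

\textup{(i)} The relation
\begin{equation}\label{eq:transplant}
(Uf)_u=U_0(f_u)\qquad\text{for all }f\in C^\infty(P),\ u\in\cF
\end{equation}
defines a linear bijection between the intertwining operators $U:L^2(P)\to L^2(P')$ and the bounded $G$-equivariant operators $U_0:L^2(\Gamma\ba G)\to L^2(\Gamma'\ba G)$. It respects products and adjoints. In particular, $U$ is unitary if and only if $U_0$ is.

\textup{(ii)} If $U$ is an intertwining operator and $D$ is any natural operator on $E_V$, then $D_{M'}(US)=U(D_MS)$ for every smooth section $S$.
\end{prop}

\begin{proof}
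Let $U$ be an intertwining operator. The functions $r_{\omega,w}$ on $\cF$ are $G$-invariant, so they are real continuous functions on $Y=G\ba\cF$. By Theorem~\ref{thm:ambrose} they separate the points of $Y$. By \eqref{eq:commute} and the Stone--Weierstrass theorem,
\begin{equation}\label{eq:CY}
U(\phi f)=\phi\,Uf\qquad\text{for all }\phi\in C(Y).
\end{equation}
Let $f$ be smooth. Then $Uf$ is smooth by Lemma~\ref{lem:basic}, and by \eqref{eq:fu} the $L^2$-norms $\|f_u\|$ and $\|(Uf)_u\|$ are continuous functions of $y=Gu$. From \eqref{eq:fubini} and \eqref{eq:CY} we obtain
\[
\int_Y|\phi|^2\,\|(Uf)_u\|^2\,dy=\|U(\phi f)\|^2\le\|U\|^2\int_Y|\phi|^2\,\|f_u\|^2\,dy .
\]
Since $\phi$ is arbitrary and $dy$ has full support, $\|(Uf)_u\|\le\|U\|\,\|f_u\|$ for every $u\in\cF$. For fixed $u$ the $f_u$ exhaust $C^\infty(\Gamma\ba G)$, so there is a unique bounded operator $U_u:L^2(\Gamma\ba G)\to L^2(\Gamma'\ba G)$ with $U_u(f_u)=(Uf)_u$ for all smooth $f$.

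We show that $U_u$ does not depend on $u$. Moves commute with $G$, so $(\tau_\omega f)_u=f_{u\cdot\omega}$. Hence
\[
U_{u\cdot\omega}(f_{u\cdot\omega})=(Uf)_{u\cdot\omega}=(\tau_\omega Uf)_u=(U\tau_\omega f)_u=U_u(f_{u\cdot\omega}).
\]
Thus $U_{u\cdot\omega}=U_u$. Since any two frames of $X$ differ by a move, all the $U_u$ are equal to one operator $U_0$, which satisfies \eqref{eq:transplant}. It is $G$-equivariant because, by \eqref{eq:fu},
\[
U_0\rho(h)f_u=U_0f_{hu}=(Uf)_{hu}=\rho(h)(Uf)_u=\rho(h)U_0f_u .
\]

Conversely, let $U_0$ be bounded and $G$-equivariant. It commutes with the left invariant vector fields, so it is bounded on each Sobolev space and maps $C^\infty(\Gamma\ba G)$ continuously into $C^\infty(\Gamma'\ba G)$. For smooth $f$, the map $u\mapsto f_u$ is smooth with values in $C^\infty(\Gamma\ba G)$, so $(Uf)(u):=(U_0f_u)(1)$ is a smooth function on $\cF$. By \eqref{eq:fu}, $(Uf)(gu)=(U_0f_u)(g)$. This shows that $Uf$ is $\Gamma'$-invariant and that \eqref{eq:transplant} holds. By \eqref{eq:fubini}, $U$ is bounded. We have $(\tau_\omega f)_u=f_{u\cdot\omega}$, and $(\phi f)_u=\phi(u)f_u$ for $\phi\in C^\infty(Y)$. So \eqref{eq:transplant} implies that $U$ commutes with every $\tau_\omega$ and with multiplication by $e^{i\langle R,w\rangle}$, that is, $U$ is an intertwining operator.

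Clearly each of $U$ and $U_0$ determines the other through \eqref{eq:transplant}, and products correspond to products. Adjoints correspond to adjoints because $\langle Uf,f'\rangle=\int_Y\langle U_0f_u,f'_u\rangle\,dy$. This proves (i).

For (ii), note that $D_M$ and $D_{M'}$ both lift to the operator $D_X$, which commutes with $G$. Like any differential operator of finite order, $D_X$ can be written uniquely as a finite sum $\sum_mc_m\circ\nabla^{(m)}$, where $\nabla^{(m)}$ is the symmetrized $m$-th covariant derivative and $c_m$ is a smooth bundle map. By uniqueness, the $c_m$ are $G$-invariant. On the frame bundle, the components of the $m$-th covariant derivative of a section are obtained by applying products of $m$ fields $Z_{e_j}$ to its components. So $D_X$ acts on the components of $S$ by a matrix whose entries are sums of terms $\phi\,Z_{e_{j_1}}\cdots Z_{e_{j_m}}$, with $\phi\in C^\infty(Y)$. These commute with $U$, by \eqref{eq:CY} and Lemma~\ref{lem:basic}.
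\end{proof}

We can now prove the converse of Sunada's theorem.

\begin{theorem}\label{thm:main}
Let $M$ and $M'$ be compact Riemannian $n$-manifolds. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $M$ and $M'$ are strongly isospectral.
\item[(ii)] Every $D\in\cD$ has the same lowest eigenvalue, with the same multiplicity, on $M$ and on $M'$.
\item[(iii)] There are a simply connected Riemannian manifold $X$ and representation equivalent discrete subgroups $\Gamma,\Gamma'$ of $\Iso(X)$, acting freely, such that $M$ is isometric to $\Gamma\ba X$ and $M'$ is isometric to $\Gamma'\ba X$.
\end{enumerate}
\end{theorem}

\begin{proof}
The operators in $\cD$ are natural, self-adjoint and elliptic, so (i) implies (ii).

Assume (ii). By Corollary~\ref{coro:equiv} there is a unitary intertwining operator $U:L^2(P)\to L^2(P')$. By Lemma~\ref{lem:cover} we may write $M=\Gamma\ba X$ and $M'=\Gamma'\ba X$ with $X$ simply connected. By Proposition~\ref{prop:transplant}(i), $U$ comes from a unitary $G$-equivariant operator $L^2(\Gamma\ba G)\to L^2(\Gamma'\ba G)$, where $G=\Iso(X)$. This is (iii).

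That (iii) implies (i) is the generalized Sunada theorem \cite{DG}, \cite{Be}. It also follows from Proposition~\ref{prop:transplant}: a unitary $U_0$ gives a unitary $U$, and $S\mapsto US$ maps each eigenspace of $D_M$ isomorphically onto the eigenspace of $D_{M'}$ with the same eigenvalue.
\end{proof}

When multiplicities are ignored, we obtain a comparison theorem.

\begin{theorem}\label{thm:sets}
Let $M$ and $M'$ be compact Riemannian $n$-manifolds. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] For every natural self-adjoint elliptic operator $D$, each eigenvalue of $D_M$ is an eigenvalue of $D_{M'}$.
\item[(ii)] $\lambda(D,M')\le\lambda(D,M)$ for every $D\in\cD$.
\item[(iii)] Up to isometry, $M=\Gamma\ba X$ and $M'=\Gamma'\ba X$ have the same universal cover $X$, and every irreducible representation of $G=\Iso(X)$ that occurs in $L^2(\Gamma\ba G)$ occurs in $L^2(\Gamma'\ba G)$.
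\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii). For every nonzero invariant subspace $\cH\subset L^2(P)$ and every $D\in\cD$ we have $\lambda(D,P')\le\lambda(D,\cH)$. So, by Theorem~\ref{thm:convex}, there is a nonzero intertwining operator $\cH\to L^2(P')$. In particular, Lemma~\ref{lem:cover} gives the common cover $X$. Let $Q_0$ be the orthogonal projection onto an irreducible subrepresentation $\pi$ of $L^2(\Gamma\ba G)$. By Proposition~\ref{prop:transplant}(i), it corresponds to the orthogonal projection $Q$ onto a nonzero invariant subspace of $L^2(P)$. Hence there is an intertwining operator $U$ with $UQ\neq0$. Then $U_0Q_0\neq0$, so $\pi$ occurs in $L^2(\Gamma'\ba G)$. This proves (iii).

Assume (iii), and let $S\neq0$ be an eigensection of $D_M$. Choose $f$ in the image of $S$ and $u\in\cF$ with $f_u\neq0$. Then $f_u$ has a nonzero projection to some irreducible summand of $L^2(\Gamma\ba G)$. Let $U_0$ be this projection, followed by an equivariant embedding of the summand into $L^2(\Gamma'\ba G)$. The corresponding operator $U$ satisfies $(Uf)_u=U_0f_u\neq0$. By Proposition~\ref{prop:transplant}(ii), $US$ is a nonzero eigensection of $D_{M'}$ with the same eigenvalue as $S$.
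\end{proof}

\begin{coro}\label{coro:simply}
Let $M$ and $M'$ be compact Riemannian $n$-manifolds, with $M$ simply connected. Then $M'$ is isometric to $M$ in each of the following cases.
\begin{enumerate}
\item[(i)] $M'$ is strongly isospectral to $M$.
\item[(ii)] $M'$ is simply connected and $\lambda(D,M')\le\lambda(D,M)$ for every $D\in\cD$.
\end{enumerate}
\end{coro}

\begin{proof}
In both cases $M$ is the universal Riemannian cover of $M'$, by Theorem~\ref{thm:sets}. This settles (ii). In case (i) the volumes are equal by Weyl's law, so the covering has one sheet.
\end{proof}

Two subgroups of a finite group are \emph{almost conjugate} if they have the same number of elements in each conjugacy class. We say that $M$ and $M'$ are \emph{Sunada isospectral} if there are a compact Riemannian manifold $\widehat M$, a finite group of isometries of $\widehat M$, and almost conjugate subgroups $H,H'$ of it, acting freely, such that $M$ and $M'$ are isometric to $H\ba\widehat M$ and $H'\ba\widehat M$.

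\begin{coro}\label{coro:finite}
Let $M$ be a compact Riemannian manifold whose universal cover has a discrete isometry group. Then every manifold strongly isospectral to $M$ is Sunada isospectral to $M$, and there are only finitely many such manifolds up to isometry. This holds, in particular, if $M$ has negative sectional curvature and is not locally symmetric.
\end{coro}

\begin{proof}
We use the notation of Theorem~\ref{thm:main}(iii). Since $G$ is discrete, $\Gamma$ and $\Gamma'$ have finite index in $G$. The indices are equal, being the dimensions of equivalent representations. Let $\Gamma_0$ be the intersection of the conjugates of $\Gamma\cap\Gamma'$ in $G$, and set $\widehat M=\Gamma_0\ba X$, $H=\Gamma/\Gamma_0$ and $H'=\Gamma'/\Gamma_0$. The permutation representations of the finite group $F=G/\Gamma_0$ on $H\ba F$ and $H'\ba F$ are equivalent. The character of the first one on a conjugacy class $c$ is $[F:H]\,|c\cap H|/|c|$, so $H$ and $H'$ are almost conjugate.

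The group $G$ is finitely generated because $\Gamma$ is. So it has finitely many subgroups of a given index, which gives the finiteness. For the last assertion we use Eberlein's theorem \cite{Eb}: if the universal cover of a compact nonpositively curved manifold of dimension at least two is irreducible and not symmetric, then its isometry group is discrete.
\end{proof}

The hypothesis on the isometry group cannot be removed, since the hyperbolic examples of Vign\'eras \cite{Vi} do not come from a finite group (see \cite{Ch}).

\begin{rem}\label{rem:open}
\textbf{Open questions.}

(i) In constant curvature, \cite{Pe1} and \cite{La} use a single Laplace operator on each bundle $E_V$, but its whole spectrum. We use only lowest eigenvalues, but of a family of operators on each bundle. Do the spectra of the operators $\nabla^*\nabla$ on all the $E_V$ suffice for Theorem~\ref{thm:main}?

(ii) The proof of Theorem~\ref{thm:convex} uses representations $V$ of unbounded dimension. Is there, for each $n$, one representation $V$ such that the spectra of the natural operators on $E_V$ determine the universal cover?
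\end{rem}

\section{Some applications and examples}\label{sec:applications}

We begin with some geometric and topological properties that, in contrast with those studied in \cite{LMR} and \cite{Te}, are preserved by strong isospectrality.

\begin{prop}\label{prop:audible}
Let $M$ and $M'$ be strongly isospectral.
\begin{enumerate}
\item[(i)] They are locally isometric, their restricted holonomy groups are conjugate in $\mathrm O(n)$, and $\pi_k(M)\cong\pi_k(M')$ for all $k\ge2$. In particular, if $M$ is K\"ahler then $M'$ is locally K\"ahler.
\item[(ii)] There is a graded linear isomorphism $H^*(M,\C)\to H^*(M',\C)$ that sends $1$ to $1$ and commutes with multiplication by each Pontryagin class. In particular, the rings generated by the real Pontryagin classes are isomorphic.
\item[(iii)] If $M$ is oriented, then $M'$ has an orientation for which the two manifolds have the same Pontryagin numbers and the same signature.
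\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Theorem~\ref{thm:main}(iii). The objects in (i) depend only on $X$.

Let $U$ be a unitary intertwining operator. By Proposition~\ref{prop:transplant}(ii), it induces a bijection between the smooth $p$-forms on $M$ and on $M'$ that commutes with $d$ and with exterior multiplication by the Pontryagin forms. Moreover $U1$ is a nonzero constant, since $d(U1)=0$. Dividing by this constant gives (ii).

If $M$ is oriented, then $M'$ is orientable by (ii). We lift the orientation to $X$ and give $M'$ the induced one. Let $\operatorname{sgn}:G\to\{\pm1\}$ be the orientation character, which is trivial on $\Gamma$ and $\Gamma'$. A product of Pontryagin forms of total degree $n$ on $X$ is $G$-invariant. So it is a function $f$ times the volume form, where $f$, regarded as a function on $\cF$, satisfies $f(gu)=\operatorname{sgn}(g)f(u)$. If $\operatorname{sgn}$ is nontrivial, its integral over $\Gamma\ba G$ is zero, and \eqref{eq:fubini} shows that the corresponding Pontryagin number of $M$ vanishes. The same holds for $M'$. If $\operatorname{sgn}$ is trivial, \eqref{eq:fubini} shows that this number equals
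\[
\vol(\Gamma\ba G)\int_Yf\,dy=\frac{\vol(M)}{\vol(Y)}\int_Yf\,dy ,
\]
and $\vol(M)=\vol(M')$. The signatures then agree by Hirzebruch's theorem.
\end{proof}

For instance, strongly isospectral orientable $4$-manifolds with first Betti number zero have isomorphic real cohomology rings, because their intersection forms have the same rank and signature.

Next we consider a homogeneous space $G/K$, where $G$ need not be the full isometry group and the discrete subgroups may have torsion.

\begin{theorem}\label{thm:homog}
Let $G$ be a Lie group and $K$ a compact subgroup such that $G/K$ is connected, and fix a $G$-invariant Riemannian metric on $G/K$. Let $\Gamma$ and $\Gamma'$ be discrete cocompact subgroups of $G$. Suppose that every $G$-invariant self-adjoint operator of Laplace type on a homogeneous Hermitian vector bundle over $G/K$ has the same lowest eigenvalue, with the same multiplicity, on $\Gamma$-invariant and on $\Gamma'$-invariant sections. Then $L^2(\Gamma\ba G)$ and $L^2(\Gamma'\ba G)$ are equivalent representations of $G$.
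\end{theorem}

\begin{proof}
Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be an $\mathrm{Ad}(K)$-invariant splitting. Take $W_1=\mathfrak p$, with the inner product given by the metric, and $W_0=0$. Since $G$ is unimodular, $\Gamma\ba G$ and $\Gamma'\ba G$ are $(K,W)$-spaces, with $Z_w$ the left invariant vector field defined by $w$. The operators \eqref{eq:D} are $G$-invariant self-adjoint operators of Laplace type on the bundles $G\times_KV^*$. By Corollary~\ref{coro:equiv}, there is a unitary operator $L^2(\Gamma\ba G)\to L^2(\Gamma'\ba G)$ commuting with right translation by $K$ and by $\exp\mathfrak p$. These sets generate an open subgroup containing $K$, which is all of $G$ because $G/K$ is connected.
\end{proof}

\begin{example}\label{ex:A5}
We finish by showing that the multiplicities in Theorem~\ref{thm:main}(ii) are needed, using the idea of fixed point equivalent subgroups from \cite{LMNR}. Let $X=\mathrm{SU}(3)$ with a bi-invariant metric, let $A_5\subset\mathrm{SO}(3)\subset\mathrm{SU}(3)$ act by left translations, and let $\Gamma$ be generated by an involution $\gamma\in A_5$. Every irreducible representation of $A_5$ has a nonzero vector fixed by $\gamma$. Indeed, otherwise $\gamma$ would act as $-\mathrm{Id}$; the representation would be faithful, since $A_5$ is simple, and $\gamma$ would be central.

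Each eigenspace of a natural self-adjoint elliptic operator on $X$ is a representation of $A_5$, so it contains a nonzero $\Gamma$-invariant section. Therefore every such operator has the same set of eigenvalues on $X$ and on $\Gamma\ba X$. These manifolds are not strongly isospectral, since their volumes differ. The same example shows that $M'$ has to be assumed simply connected in Corollary~\ref{coro:simply}(ii).
\end{example}

\end{document}
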